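\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Ga}{{\mathbb G}_a}
\newcommand{\E}{{\mathcal E}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\N}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\m}{{\mathfrak m}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{ex}[subsection]{Example}

\begin{document}

\title[Coverings of flag varieties]{Frobenius direct images and
Lazarsfeld's covering theorem in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Lazarsfeld proved that the vector bundle $\E$ of a branched covering of
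complex projective space has $\E(-1)$ globally generated. We prove this
in every characteristic, for coverings which may be wild or inseparable,
and we extend it to flag varieties: the bundle of a covering of $G/P$ is
a quotient of a sum of fundamental line bundles, provided that the
characteristic is zero or exceeds the edge multiplicities of the Dynkin
diagram. Some condition of this kind is necessary. The proof rests on a
description of high Frobenius direct images of line bundles on $G/P$.
\end{abstract}

\maketitle

\tableofcontents

In \cite{L}, Lazarsfeld attached to a branched covering $f:X\to Y$ of
smooth projective varieties the vector bundle $\E=(f_*\OO_X/\OO_Y)^*$.
He showed that $\E(-1)$ is globally generated when $Y$ is a complex
projective space, and deduced a theorem of Barth type for $X$. His proof
uses Kodaira vanishing on $X$. Every smooth projective variety is a
covering of projective space, so this argument is unavailable in
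characteristic $p$, and one is left with the question of whether the
result is still true there. We will show that it is. The method also
applies to a flag variety $Y=G/P$, where the correct statement turns out
to be that $\E$ is a quotient of a direct sum of the line bundles which
generate the nef cone.

Over the complex numbers, the extension to flag varieties has a long
history. Kim \cite{K1,K2}, Manivel \cite{M} and Kim and Manivel
\cite{KM} proved that $\E$ is globally generated, or ample, for several
families, including ordinary and Lagrangian Grassmannians and quadrics
of small dimension. They too relied on vanishing theorems. It was
conjectured by Debarre and by Kim and Manivel (see \cite{KM,D}) that
$\E$ is always globally generated, and that it is ample if $Y$ has
Picard number one. Less is known in positive characteristic. Ein
\cite{E} studied the ramification divisors of coverings of $\PP^n$.
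Carvajal-Rojas and Patakfalvi \cite{CP} studied the case where $f$ is
the Frobenius map, and noticed that characteristic two is exceptional
for quadrics.

Our proof uses no vanishing theorem on $X$. All that we need from $X$ is
the surjectivity of the Frobenius trace on $\omega_X$. The use of this
map to prove global generation is due to Smith \cite{S} and Keeler
\cite{Ke}. It reduces the problem to a question about the homogeneous
bundles $F^e_*L$, with $L$ a fixed line bundle on $Y$ and $e$ large. On
projective space these are sums of line bundles, but on other flag
varieties they are very complicated. Theorem~\ref{thm:frob} isolates the
one feature that matters for us: modulo its global sections, $F^e_*L$ is
a subbundle of a sum of inverses of fundamental line bundles. To prove
it, we use the action of a Frobenius kernel to reduce to a short list of
vectors in one fibre, and we deal with these by splitting Schubert
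divisors.

The main result is theorem~\ref{thm:main}. It holds for all finite maps
to $G/P$, surjective or not. There is no restriction on the
characteristic if $G$ is simply laced. Otherwise we must exclude $p=2$,
and also $p=3$ for $G_2$. In these excluded cases we prove only that
$\E$ is globally generated, and example~\ref{ex:quadric} shows that it
need not be ample. The theorem passes to characteristic zero by
reduction modulo $p$, where it gives a stronger form of the conjectures
above. The last section has applications to adjoint bundles and a Barth
type theorem for $\ell$-adic cohomology.

\section{Flag varieties}\label{sec:flag}

Let $k$ be an algebraically closed field, and let $G$ be a simply
connected semisimple group over $k$. Fix a maximal torus, a Borel
subgroup and a smooth proper parabolic subgroup $T\subset B\subset P$.
Put $Y=G/P$ and $n=\dim Y$, and let $o\in Y$ be the base point. The
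roots of $B$ are taken to be positive, and $U$ denotes the unipotent
radical of the \emph{opposite} Borel subgroup. Set
$$
m=\begin{cases}
1 & \text{if $G$ is simply laced,}\\
3 & \text{if $G$ has a factor of type $G_2$,}\\
2 & \text{otherwise.}
\end{cases}
$$

Let $I$ be the set of simple roots which are not roots of the Levi
factor of $P$. For a minimal coset representative $w$ in the Weyl group,
the Schubert variety $Y^w$ is the closure of $Uwo$. Its codimension is
the length of $w$. The complement of the big cell $Y^\circ=Uo$ is the
union of the divisors $D_\alpha=Y^{s_\alpha}$ with $\alpha\in I$. The
\emph{fundamental line bundles} $L_\alpha=\OO_Y(D_\alpha)$ form a basis
of the Picard group. Each is globally generated, and defines the
projection $Y\to G/P_\alpha$ to a flag variety of Picard number one.
Given a combination $\lambda=\sum_{\alpha\in I}\lambda_\alpha\varpi_\alpha$
of fundamental weights, we write
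$$
D(\lambda)=\sum\lambda_\alpha D_\alpha,\qquad L(\lambda)=\OO_Y(D(\lambda)).
$$
The weight is dominant if all $\lambda_\alpha\ge0$. We have
$\omega_Y^{-1}\cong L(\lambda)$ for a weight with all
$\lambda_\alpha\ge2$.

We will use the following standard results. The third is Chevalley's
formula.

\begin{enumerate}
\item[(F1)] If $\lambda$ is dominant, then $H^i(Y,L(\lambda))=0$ for
$i>0$ \cite[II.4.5]{J}.

\item[(F2)] Schubert varieties are normal. In positive characteristic,
$Y$ has a Frobenius splitting which is compatible with all of the $Y^w$
\cite[2.2.5, 3.2.2]{BK}.

\item[(F3)] If $\mu$ is dominant, then the translate $wD(\mu)$ does not
contain $Y^w$, and
$$
(wD(\mu))|_{Y^w}=\sum\langle\mu,\beta^\vee\rangle\,Y^{ws_\beta}.
$$
The sum is over the positive roots $\beta$ for which $ws_\beta$ is a
minimal coset representative of length one more than $w$ \cite{C}.
\end{enumerate}

The ring $k[U]$ is a polynomial ring with a variable for each positive
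root. The big cell is a copy of the unipotent radical $U_P$ of the
parabolic opposite to $P$, so that $k[Y^\circ]$ is a polynomial ring in
variables $x_\beta$, one for each positive root outside the Levi factor.
The action of $T$ grades both rings by the root lattice. We normalize
signs so that $x_\beta$ has degree $\beta$. The coaction
$$
k[Y^\circ]\to k[U]\otimes k[Y^\circ]
$$
preserves degrees. By the \emph{height} of a homogeneous element we mean
the sum of the coefficients of its degree in the basis of simple roots.

We always regard $H^0(L(\lambda))$ as the space of polynomials on
$Y^\circ$ with poles bounded by $D(\lambda)$. It is graded and stable
under $U$. Let $\alpha\in I$. The translate by $s_\alpha$ of the section
of $L_\alpha$ defining $D_\alpha$ corresponds to a polynomial of degree
$\alpha$, and so to a multiple of $x_\alpha$. Therefore
\begin{equation}\label{eq:divx}
\dv(x_\alpha)=s_\alpha D_\alpha-D_\alpha .
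\end{equation}
We also have $s_\alpha D_\gamma=D_\gamma$ for $\gamma\ne\alpha$.

\begin{lemma}\label{lemma:power}
Let $\lambda$ be dominant and let $V=H^0(L(\lambda))$. Suppose that
$z\in k[Y^\circ]$ is homogeneous, that $z\notin V$, and that $uz-z\in V$
for all $u\in U(k)$. Then $z$ is a scalar multiple of $x_\alpha^j$ for
some $\alpha\in I$ and $j>\lambda_\alpha$.
\end{lemma}

\begin{proof}
Since $z\notin V$, it has a pole of order $j>\lambda_\alpha$ along some
$D_\alpha$. By (\ref{eq:divx}), $z/x_\alpha^j$ restricts to a nonzero
rational function on $D_\alpha$. An element of $U(k)$ changes $z$ by a
function with a pole of lower order along $D_\alpha$, and it changes
$x_\alpha$ by a constant. The restriction is therefore invariant under
$U$. It must be constant, because $U$ has a dense orbit in $D_\alpha$.
As $D_\alpha$ is stable under $T$, it follows that $z$ has degree
$j\alpha$. Since $\alpha$ is simple, the only monomial of this degree is
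$x_\alpha^j$.
\end{proof}

\section{Frobenius kernels}\label{sec:kernels}

In this section and the next, $k$ has characteristic $p>0$. We write $F$
for the absolute Frobenius and $q=p^e$. Let $U_e\subset U$ be the $e$th
Frobenius kernel, and let $\Lambda=k[U_e]^*$ be its algebra of
distributions. This is graded by nonpositive combinations of simple
roots, and its augmentation ideal $J$ is nilpotent.

\begin{lemma}\label{lemma:gens}
If $p>m$, then the algebra $\Lambda$ is generated by homogeneous elements
of degrees $-p^i\alpha$, where $\alpha$ is simple and $0\le i<e$.
\end{lemma}

\begin{proof}
Any lift of a basis of $J/J^2$ generates $\Lambda$. The dual of $J/J^2$
is the space of primitive elements of $k[U_e]$, that is, of
homomorphisms $U_e\to\Ga$. The homomorphisms from the Frobenius kernel
$\Spec k[t]/(t^q)$ of a root subgroup to $\Ga$ are spanned by the
$t^{p^i}$ with $i<e$. So it is enough to show that every homomorphism
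$\chi:U_e\to\Ga$ vanishes on the Frobenius kernels of the nonsimple root
subgroups.

We use descending induction on the height. Write a nonsimple positive
root as a sum $\beta+\beta'$ of two positive roots. The commutator
formula reads
$$
\bigl(u_{-\beta}(s),u_{-\beta'}(t)\bigr)
=\prod_{a,b>0}u_{-a\beta-b\beta'}(c_{ab}s^at^b),
$$
where the $c_{ab}$ are integers and $1\le|c_{11}|\le m$. Apply $\chi$ to
this identity over $k[s,t]/(s^q,t^q)$. By induction we get
$\chi(u_{-\beta-\beta'}(c_{11}st))=0$. Since $c_{11}$ is nonzero in $k$
and $1,st,\ldots,(st)^{q-1}$ are linearly independent, the assertion
follows.
\end{proof}

The fibre of $F^e_*L(\lambda)$ at $o$ is the graded ring
$$
Z=k[Y^\circ]/(x_\beta^q),
$$
with the action of $k$ twisted by Frobenius. As $k$ is perfect, the
twist has no effect on subspaces or their dimensions. The group scheme
$U_e$ fixes all $q$th powers, so it acts on $Z$. Its only invariants are
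the constants, because $\Spec Z$ is the Frobenius kernel of $U_P$, which
acts on itself by translation. Note that the maps $k[Y^\circ]\to Z$ and
$k[U]\to k[U_e]$ are bijective in heights less than $q$.

The next lemma is a weight estimate of the kind used by Andersen
\cite{A} to study extensions of modules for Frobenius kernels.

\begin{lemma}\label{lemma:socle}
Suppose that $p>m$. Let $\lambda$ be dominant, let $V=H^0(L(\lambda))$,
and let $h$ be the largest height occurring in $V$. Assume that
$q/p+h<q$, so that we may view $V$ as a subspace of $Z$. Then any graded
$U_e$-submodule $A\subseteq Z$ which properly contains $V$ contains
$x_\alpha^j$, for some $\alpha\in I$ and some $j$ with
$$
\lambda_\alpha<j\le q/p+h .
$$
\end{lemma}

\begin{proof}
Since $J$ is nilpotent, there is a homogeneous $z\in A$ with $z\notin V$
and $Jz\subseteq V$. The constants lie in $V$, so $z$ is not invariant.
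By lemma~\ref{lemma:gens}, there is an element $\theta\in J$ of degree
$-p^i\gamma$, with $\gamma$ simple and $i<e$, such that $\theta z\ne0$.
Since $\theta z\in V$, the height of $z$ is at most $q/p+h$. In
particular, we may view $z$ as an element of $k[Y^\circ]$.

Write the image of $z$ under the coaction as
$1\otimes z+\sum a_\nu\otimes z_\nu$, where the $a_\nu\in k[U]$ are
distinct nonconstant monomials and the $z_\nu$ are homogeneous. All of
these have height less than $q$. The $a_\nu$ therefore remain linearly
independent in $k[U_e]$, and $Jz\subseteq V$ implies that every $z_\nu$
lies in $V$. Thus $z$ is invariant modulo $V$ under the whole of $U$,
and lemma~\ref{lemma:power} applies.
\end{proof}

\section{Frobenius direct images of line bundles}

For a coherent sheaf $\M$ and a closed point $y$, let
$\M(y)=\M/\m_y\M$.

\begin{thm}\label{thm:frob}
Let $L=L(\lambda)$ with $\lambda$ dominant. The following hold for all
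sufficiently large $e$ and all closed points $y\in Y$.
\begin{enumerate}
\item No nonzero vector in $(F^e_*L)(y)$ is killed by all maps
$F^e_*L\to\OO_Y$. In other words, $(F^e_*L)^*$ is globally generated.
\item Suppose that $p>m$. A vector in $(F^e_*L)(y)$ is killed by all
maps $F^e_*L\to L_\alpha^{-1}$, for all $\alpha\in I$, if and only if it
is the value of a global section.
\end{enumerate}
\end{thm}

The maps needed for the second part are supplied by the next lemma. Let
$c=\max_\alpha\lambda_\alpha$.

\begin{lemma}\label{lemma:split}
Let $\alpha\in I$, and suppose that $j>\lambda_\alpha$ and
$mj+c\le q-2$. Then there is a map
$\phi:F^e_*L(\lambda)\to\OO_Y(-D_\alpha)$ such that $\phi(x_\alpha^j)=1$
on $Y^\circ$.
\end{lemma}

\begin{proof}
Put $D=D_\alpha$, and
$$
\mu=j\varpi_\alpha+\sum_{\gamma\ne\alpha}\lambda_\gamma\varpi_\gamma,
\qquad
\Delta=s_\alpha D(\mu)=j\,s_\alpha D+\sum_{\gamma\ne\alpha}\lambda_\gamma D_\gamma .
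$$
Let $\partial D$ be the sum of the Schubert varieties of codimension one
in $D$. When $w=s_\alpha$, each root $\beta$ in (F3) is either $\gamma$
or $s_\alpha\gamma$ for some simple root $\gamma\ne\alpha$. We have
$$
\langle\mu,\gamma^\vee\rangle\le c,\qquad
\langle\mu,(s_\alpha\gamma)^\vee\rangle
=\langle\mu,\gamma^\vee\rangle-j\langle\alpha,\gamma^\vee\rangle\le c+mj .
$$
Hence $\Delta|_D\le(q-1)\partial D$. By (F2), $D$ is normal and
$\OO_D\to F^e_*\OO_D$ has a splitting compatible with the components of
$\partial D$. Such a splitting extends to
$F^e_*\OO_D((q-1)\partial D)$, as one checks at the generic points of
$\partial D$. We obtain a map
$$
\psi_0:F^e_*\OO_D(\Delta|_D)\to\OO_D,\qquad \psi_0(1)=1 .
$$

We lift this to $Y$. By the projection formula, any map
$$
\psi:F^e_*\OO_Y((q-1)D+\Delta)\to\OO_Y
$$
sends $F^e_*\OO_Y(\Delta-D)$ into $\OO_Y(-D)$. It therefore induces a map
$F^e_*\OO_D(\Delta|_D)\to\OO_D$. Under duality for $F^e$ and adjunction,
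this operation becomes the restriction
$$
H^0(Y,N)\to H^0(D,N|_D),\qquad N=\OO_Y\bigl((1-q)(K_Y+D)-\Delta\bigr).
$$
The weight of $N(-D)$ has coefficient at least $q-2-j$ at $\alpha$, and
at least $2(q-1)-c$ at the other elements of $I$. It is dominant, so the
restriction is surjective by (F1). Choose $\psi$ lifting $\psi_0$. The
function $\psi(1)$ is constant, so it equals $1$.

By (\ref{eq:divx}), multiplication by $x_\alpha^{-j}$ takes $L(\lambda)$
to $\OO_Y(\Delta-(j-\lambda_\alpha)D)$, which is contained in
$\OO_Y(\Delta-D)$. Thus $\phi(g)=\psi(x_\alpha^{-j}g)$ has the required
properties.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:frob}]
Since $G(k)$ is transitive on $Y(k)$ and preserves the isomorphism class
of each line bundle, we can assume that $y=o$. For any weight $\nu$ of
$P$, let $A_\nu\subseteq Z$ be the common kernel at $o$ of all maps
$F^e_*L\to L(\nu)$. We claim that $A_\nu$ is a graded $U_e$-submodule.

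For $g\in Z$, let $\tau(g)$ be the coefficient of $\prod x_\beta^{q-1}$
in $g$. Let $K$ be the divisor of the form $\bigwedge dx_\beta$; it is
supported on the $D_\alpha$. By duality, the maps $F^e_*L\to L(\nu)$ are
exactly the maps $g\mapsto\Phi(sg)$, where $\Phi$ is the trace of $F^e$
written in terms of this form, and $s$ runs over
$$
S=H^0\bigl(Y,\OO_Y((1-q)K-D(\lambda)+qD(\nu))\bigr)\subset k[Y^\circ].
$$
The value of $\Phi(g)$ at $o$ is $\tau(g)^{1/q}$ \cite[1.3]{BK}. Thus
$$
A_\nu=\{z\in Z\mid \tau(sz)=0\text{ for all }s\in S\}.
$$
The space $S$ is graded and stable under $U$. The functional $\tau$ is
homogeneous. It is also invariant under $U_e$, because $J$ lowers
heights and $\prod x_\beta^{q-1}$ has the greatest height in $Z$. Since
$U_e$ acts by ring automorphisms, the claim follows.

If $A_0\ne0$, then it contains a nonzero invariant, and hence it
contains $1$. However, the $e$th iterate of the splitting in (F2)
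extends to $F^e_*\OO_Y((q-1)\sum D_\alpha)$. When $q>c$, this gives a map
$F^e_*L\to\OO_Y$ sending $1$ to $1$. So $A_0=0$, which proves (1).

Now suppose that $p>m$, and let $V$ and $h$ be as in
lemma~\ref{lemma:socle}. For large $q$ we have
$$
m(q/p+h)+c\le q-2 .
$$
The module $A=\bigcap_{\alpha\in I}A_{-\varpi_\alpha}$ contains $V$,
since $H^0(L_\alpha^{-1})=0$. If $A\ne V$, then by
lemma~\ref{lemma:socle} it contains some $x_\alpha^j$ with
$\lambda_\alpha<j\le q/p+h$. This contradicts lemma~\ref{lemma:split}.
\end{proof}

\section{The main theorem}

We begin with a statement about sheaves on $Y$.

\begin{thm}\label{thm:cartier}
Suppose that $k$ has characteristic $p>0$. Let $\M$ be a coherent sheaf
on $Y$ which admits a surjection $F_*\M\to\M$. Put
$\N=\M\otimes\omega_Y^{-1}$ and $W=\Hom(\N,\OO_Y)$, and let $\E$ be the
kernel of the natural map $\N\to W^*\otimes\OO_Y$.
\begin{enumerate}
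\item $\N$ is globally generated, and $\N\cong(W^*\otimes\OO_Y)\oplus\E$.
\item If $p>m$, then $\E$ is a quotient of a finite direct sum of
fundamental line bundles.
\end{enumerate}
\end{thm}

\begin{proof}
Choose a presentation
$$
(L_1^{-1})^{\oplus b}\to(L_0^{-1})^{\oplus a}\to\N\to0
$$
with $L_0$ and $L_1$ ample. Let
$\delta:L_0^{\oplus a}\to L_1^{\oplus b}$ be the transpose of the first
map, so that $W$ is the kernel of $\delta$ on global sections. Tensor
the presentation with $\omega_Y$, apply the exact functor $F^e_*$, and
tensor with $\omega_Y^{-1}$. By duality for $F^e$, the result is an
exact sequence
\begin{equation}\label{eq:pres}
(F^e_*L_1^{\oplus b})^*\xrightarrow{(F^e_*\delta)^*}(F^e_*L_0^{\oplus a})^*
\to(F^e_*\M)\otimes\omega_Y^{-1}\to0 .
\end{equation}
The hypothesis gives a surjection $F^e_*\M\to\M$, and so a surjection
$$
\pi:(F^e_*L_0^{\oplus a})^*\to\N .
$$
Take $e$ large enough for theorem~\ref{thm:frob} to hold for $L_0$. Then
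$\N$ is globally generated. A nonzero element of $W$ is therefore
nonzero on some global section, which means that $H^0(\N)\to W^*$ is
onto. A linear section of this map gives the decomposition in (1).

For (2), we can also assume that $H^0(L_1)$ injects into
$(F^e_*L_1)(y)$ for every $y$. Indeed, this is true at $o$ for large
$e$, and then everywhere by homogeneity. Let $\E'\subseteq\N$ be the sum
of the images of all maps $L_\alpha\to\N$, for $\alpha\in I$. We have
$\E'\subseteq\E$, because $\Hom(L_\alpha,\OO_Y)=0$.

Fix a closed point $y$, and let $\ell$ be a linear form on
$(\N/\E')(y)$. Then $\ell\circ\pi$ is a vector in
$(F^e_*L_0^{\oplus a})(y)$, and it is killed by every map from
$F^e_*L_0^{\oplus a}$ to one of the $L_\alpha^{-1}$. By
theorem~\ref{thm:frob}, it is the value of a section
$s\in H^0(L_0^{\oplus a})$. By (\ref{eq:pres}), the value of $\delta(s)$
in $(F^e_*L_1^{\oplus b})(y)$ is zero. Therefore $\delta(s)=0$, so that
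$s\in W$. Since $\ell$ is determined by $\ell\circ\pi$, we conclude that
$$
\dim(\N/\E')(y)\le\dim W .
$$
By (1), the left side equals $\dim W+\dim(\E/\E')(y)$. Hence $\E'=\E$ by
Nakayama's lemma.
\end{proof}

Now let $k$ have any characteristic. Let $X$ be a smooth connected
projective variety, and let $f:X\to Y$ be a finite morphism. Put
$\omega_{X/Y}=\omega_X\otimes f^*\omega_Y^{-1}$. We call $f$ a
\emph{covering} if it is surjective; it need not be separable. In this
case $f$ is flat and $f_*\omega_{X/Y}\cong(f_*\OO_X)^*$. Define
$$
\E_f=\begin{cases}
(f_*\OO_X/\OO_Y)^* & \text{if $f$ is a covering,}\\
f_*\omega_{X/Y} & \text{otherwise.}
\end{cases}
$$

\begin{thm}\label{thm:main}
Let $f:X\to Y=G/P$ be a finite morphism from a smooth connected
projective variety.
\begin{enumerate}
\item $\E_f$ is globally generated. If $f$ is a covering, then
$f_*\OO_X\cong\OO_Y\oplus\E_f^*$.
\item If the characteristic of $k$ is zero or greater than $m$, then
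there is a surjection
$$
\bigoplus_{\alpha\in I}L_\alpha^{\oplus a_\alpha}\to\E_f
$$
for some integers $a_\alpha\ge0$.
\end{enumerate}
\end{thm}

\begin{proof}
First suppose that the characteristic is positive. The trace
$F_*\omega_X\to\omega_X$ is surjective because $X$ is smooth. As $f_*$
is exact, theorem~\ref{thm:cartier} applies to $\M=f_*\omega_X$. By
Serre duality on $Y$, the space $W$ is dual to $H^n(X,\omega_X)$. It is
zero if $f$ is not a covering. Otherwise it is one dimensional, and is
spanned by the transpose of $\OO_Y\to f_*\OO_X$. In both cases the sheaf
$\E$ of that theorem is $\E_f$.

In characteristic zero, the decomposition of $f_*\OO_X$ is given by the
usual trace, so it suffices to prove (2). This says that the evaluation
map
$$
\bigoplus_\alpha H^0(\E_f\otimes L_\alpha^{-1})\otimes L_\alpha\to\E_f
$$
is surjective. The variety $Y$ and the bundles $L_\alpha$ are defined
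over $\Z$. Spread $X$ and $f$ out over a finitely generated subring
$R\subset k$ containing $1/6$. After localizing $R$, we can assume that
the geometric fibres satisfy the hypotheses of the theorem, and that the
formation of $\E_f$ and of the modules
$H^0(\E_f\otimes L_\alpha^{-1})$ commutes with base change. By the
previous case, the cokernel of the evaluation map vanishes on every
closed fibre. It is therefore zero.
\end{proof}

\begin{cor}\label{cor:rankone}
Suppose that $Y$ has Picard number one, with ample generator
$\OO_Y(1)$, and that the characteristic is zero or greater than $m$.
Then $\E_f(-1)$ is globally generated. In particular, the bundle of a
covering is ample. For projective spaces and Grassmannians this holds in
every characteristic.
\end{cor}

\begin{proof}
The only fundamental line bundle is $\OO_Y(1)$, and $m=1$ for the
special linear group.
\end{proof}

\begin{remark}
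In positive characteristic, the proof only requires $X$ to be a
Cohen--Macaulay variety for which $F_*\omega_X\to\omega_X$ is
surjective. In other words, $X$ may have Cohen--Macaulay $F$-injective
singularities.
\end{remark}

The line bundles in theorem~\ref{thm:main} cannot be replaced by more
positive ones. If the characteristic is not $2$, then a double covering
branched along a smooth member of $|L_\alpha^{2}|$ has $\E_f=L_\alpha$.
The assumption on the characteristic cannot be dropped either.

\begin{ex}\label{ex:quadric}
Let $p=2$, and let $Y\subset\PP^4$ be the smooth quadric $w^2=xy+zt$.
Here $G$ has type $B_2$, so $m=2$. The formula
$$
(x:y:z:t:w)=(a^2:b^2:c^2:d^2:ab+cd)
$$
defines a covering $f:\PP^3\to Y$ of degree $4$. If $H$ is the
hyperplane class of $Y$, then $K_{\PP^3/Y}=f^*H$. By
Grothendieck--Riemann--Roch, $2c_1(\E_f)=f_*K_{\PP^3/Y}=4H$. The
restriction of $\E_f$ to a line thus has rank $3$ and degree $2$, and it
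is not ample.
\end{ex}

\section{Some applications}

Throughout this section, the characteristic is zero or greater than $m$,
and $f:X\to Y$ is a finite morphism from a smooth connected projective
variety. Our first application should be compared with the results of
Ein \cite{E} and Keeler \cite{Ke} for $Y=\PP^n$.

\begin{cor}
Suppose that $Y$ has Picard number one and $\omega_Y=\OO_Y(-\iota)$. If
$f$ is not an isomorphism, then $\omega_X\otimes f^*\OO_Y(\iota-1)$ is
globally generated. In particular, $(\det N)(-1)$ is globally generated
for the normal bundle $N$ of any smooth subvariety of $Y$ of positive
codimension.
\end{cor}

\begin{proof}
By corollary~\ref{cor:rankone}, it is enough to see that
$f^*\E_f\to\omega_{X/Y}$ is surjective. This is clear if $f$ is not a
covering. Suppose that $f$ is a covering, and that surjectivity fails at
a point over $y$. Put $R=(f_*\OO_X)(y)$. The hyperplane
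$\E_f(y)\subset R^*$ then generates a proper $R$-submodule, so it is
itself a submodule. Its annihilator $k\cdot1$ is therefore an ideal of
$R$. Thus $f$ has degree one, and it is an isomorphism.
\end{proof}

The next corollary provides a class of varieties with the property
studied in \cite{CP}.

\begin{cor}
If $Y$ has Picard number one and $k$ has characteristic $p>m$, then
$(F^e_*\OO_Y/\OO_Y)^*$ is ample for every $e\ge1$.
\end{cor}

\begin{proof}
Since $Y$ is defined over the prime field, we can apply
corollary~\ref{cor:rankone} to its $k$-linear Frobenius endomorphisms.
\end{proof}

Finally, we prove a theorem of Barth type. The deduction from positivity
follows Lazarsfeld \cite{L}, and the first step is the argument of Bloch
and Gieseker \cite{BG}. Put $n_0=\min_{\alpha\in I}\dim G/P_\alpha$.
This equals $n$ when $Y$ has Picard number one.

\begin{thm}
Let $f:X\to Y$ be a covering of degree $d$, and let $\ell$ be a prime
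which is invertible in $k$. Then
$$
f^*:H^i(Y,\Q_\ell)\to H^i(X,\Q_\ell)
$$
is an isomorphism for $i\le n_0+1-d$.
\end{thm}

\begin{proof}
By specialization and smooth proper base change, we may assume that $k$
is the algebraic closure of a finite field of characteristic $p>m$,
$p\ne\ell$. We omit coefficients and Tate twists. Write $\E=\E_f$ and
$r=d-1$. We can assume that $r>0$. Since $f_*f^*=d$, the map $f^*$ is
injective.

We claim that multiplication by $c_r(f^*\E)$ is injective on $H^i(X)$
for $i\le n_0-r$. Let $Q=\PP(f^*\E)$ be the bundle of one dimensional
quotients, and let $\xi=c_1(\OO_Q(1))$. The surjection of
theorem~\ref{thm:main} and the sections of the $L_\alpha$ define a
morphism $g$ from $Q$ to a projective space, with
$g^*\OO(1)=\OO_Q(1)$. At any point of $Q$, some summand $L_\alpha$ maps
onto $\OO_Q(1)$, and then the value of $g$ determines the image of the
point in $G/P_\alpha$. Also $g$ is injective on the fibres of $Q\to X$.
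Hence the fibres of $g$ have dimension at most $n-n_0$. It follows that
$Rg_*\Q_\ell[\dim Q]$ is a direct sum of shifts of pure perverse sheaves
by at most $n-n_0$ in either direction \cite[4.2.4, 5.4.5]{BBD}. The
hard Lefschetz theorem for these sheaves \cite[5.4.10]{BBD} shows that
multiplication by $\xi$ is injective on $H^j(Q)$ for
$$
j<\dim Q-(n-n_0)=n_0+r-1 .
$$
Write $c_t=c_t(f^*\E)$, and suppose that $a\in H^i(X)$ satisfies
$c_ra=0$. Then $\xi$ kills
$$
(\xi^{r-1}-c_1\xi^{r-2}+\cdots\pm c_{r-1})\,a\in H^{i+2r-2}(Q).
$$
If $i\le n_0-r$, this class must vanish, and so $a=0$. This proves the
claim.

The decomposition $f_*\OO_X=\OO_Y\oplus\E^*$ gives a closed embedding
$j$ of $X$ in the total space $E$ of $\E$, compatible with the maps to
$Y$. Let $\sigma:Y\to E$ be the zero section. The Gysin map
$\sigma_*:H^i(Y)\to H^{i+2r}_c(E)$ is an isomorphism, whose inverse is
integration along the fibres. Hence $j_*a=\sigma_*f_*a$ for
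$a\in H^i(X)$. Restricting to $X$ and using the self intersection
formula, we get
$$
c_r(N_{X/E})\,a=c_r(f^*\E)\,f^*f_*a .
$$
The case $a=1$ gives $c_r(N_{X/E})=d\,c_r(f^*\E)$. Therefore
$c_r(f^*\E)(da-f^*f_*a)=0$. When $i\le n_0-r$, the claim shows that
$a=\frac1d f^*f_*a$.
\end{proof}

\begin{thebibliography}{BBD}

\bibitem[A]{A} H. H. Andersen, {\em Extensions of modules for algebraic
groups}, Amer. J. Math. 106 (1984)

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, {\em Faisceaux
pervers}, Ast\'erisque 100 (1982)

\bibitem[BG]{BG} S. Bloch, D. Gieseker, {\em The positivity of the Chern
classes of an ample vector bundle}, Invent. Math. 12 (1971)

\bibitem[BK]{BK} M. Brion, S. Kumar, {\em Frobenius splitting methods in
geometry and representation theory}, Birkh\"auser (2005)

\bibitem[CP]{CP} J. Carvajal-Rojas, Zs. Patakfalvi, {\em Varieties with
ample Frobenius-trace kernel}, arXiv preprint (2021)

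\bibitem[C]{C} C. Chevalley, {\em Sur les d\'ecompositions cellulaires des
espaces $G/B$}, Proc. Sympos. Pure Math. 56, Part 1, AMS (1994)

\bibitem[D]{D} O. Debarre, {\em On coverings of simple abelian
varieties}, Bull. Soc. Math. France 134 (2006)

\bibitem[E]{E} L. Ein, {\em The ramification divisors for branched
coverings of $\PP^n_k$}, Math. Ann. 261 (1982)

\bibitem[J]{J} J. C. Jantzen, {\em Representations of algebraic groups},
2nd ed., AMS (2003)

\bibitem[Ke]{Ke} D. S. Keeler, {\em Fujita's conjecture and Frobenius
amplitude}, Amer. J. Math. 130 (2008)

\bibitem[K1]{K1} M. Kim, {\em Barth--Lefschetz type theorem for branched
coverings of Grassmannians}, J. Reine Angew. Math. 470 (1996)

\bibitem[K2]{K2} M. Kim, {\em On branched coverings of quadrics}, Arch.
Math. 67 (1996)

\bibitem[KM]{KM} M. Kim, L. Manivel, {\em On branched coverings of some
homogeneous spaces}, Topology 38 (1999)

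\bibitem[L]{L} R. Lazarsfeld, {\em A Barth-type theorem for branched
coverings of projective space}, Math. Ann. 249 (1980)

\bibitem[M]{M} L. Manivel, {\em Vanishing theorems for ample vector
bundles}, Invent. Math. 127 (1997)

\bibitem[S]{S} K. E. Smith, {\em Fujita's freeness conjecture in terms of
local cohomology}, J. Algebraic Geom. 6 (1997)

\end{thebibliography}

\end{document}
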